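\documentclass[a4paper,12pt,intlimits,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\e{\varepsilon}
\def\H{{\mathcal H}}
\def\D{{\mathcal D}}
\def\E{{\mathcal E}}
\def\Y{{\mathcal Y}}
\def\X{{\mathcal X}}
\def\NN{{\mathcal N}}
\def\RR{{\mathcal R}}
\def\TT{{\mathcal T}}
\def\re{{\rm Re}\,}
\def\im{{\rm Im}\,}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}
\title[Finite time cascades]{Finite time cascades for defocusing Szeg\H{o} and half-wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B44, 35Q55, 35L05}
\maketitle

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
Nous construisons des potentiels polynomiaux d\'efocalisants pour lesquels l'\'equation de demi-onde et l'\'equation de Szeg\H{o} sur le cercle ont des solutions r\'eguli\`eres explosant en temps fini, bien que l'\'energie soit coercive et sous-critique. Les donn\'ees correspondantes sont denses dans l'espace d'\'energie, et nous d\'eterminons la vitesse d'explosion.
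\end{abstract}
\renewcommand{\abstractname}{Abstract}
\begin{abstract}
We construct defocusing polynomial potentials $P$ for which the equations
$$i\partial_tu-|D|u=\nabla P(u)\ ,\qquad i\partial_tu=\Pi\nabla P(u)$$
on the circle have smooth solutions which blow up in finite time. The conservation laws bound the $H^{1/2}$ norm, and every polynomial is subcritical with respect to this norm. The potential may be that of the cubic equations plus an arbitrarily small multiple of a nonnegative polynomial of higher order. The smooth data which blow up before any given positive time are dense in the energy space, and we find the blow-up rate of the solutions that we construct. Thus the logarithmic failure of the embedding of $H^{1/2}$ into $L^\infty$ is a true obstruction to global regularity.
\end{abstract}

\section{Introduction}

\subsection{The Szeg\H{o} and half-wave equations}
Let $\T=\R/2\pi\Z$, and let $\Pi$ be the Szeg\H{o} projector onto the nonnegative Fourier modes. We write $u=X+iY$. For a real polynomial $P$ in $(X,Y)$, we set $\nabla P=\partial_XP+i\partial_YP=2\partial_{\overline u}P$. We study the half-wave equation
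\begin{equation}\label{HW}
i\partial_tu-|D|u=\nabla P(u)
\end{equation}
and the Szeg\H{o} equation
\begin{equation}\label{SZ}
i\partial_tu=\Pi\nabla P(u)\ ,\qquad u=\Pi u\ .
\end{equation}
Equation (\ref{HW}) conserves $\frac12\sum|n||\hat u(n)|^2+\int_\T P(u)\frac{dx}{2\pi}$, and (\ref{SZ}) conserves each of these two terms. If $P$ has a positive definite leading part, solutions are therefore bounded in $H^{1/2}$, hence in every $L^p$ with $p<\infty$. In this sense both equations are energy-subcritical, whatever the degree of $P$. They are locally well-posed in $H^s$ for $s>\frac12$, and a smooth solution remains smooth as long as it is bounded in $L^\infty$.

For $P=\frac14|u|^4$, (\ref{SZ}) is the cubic Szeg\H{o} equation, which G\'erard and Grellier \cite{GG1} proposed as a model of Hamiltonian evolution without dispersion. It is the resonant part of the cubic half-wave equation \cite{GG3}. Its action-angle variables \cite{GG2} confine generic solutions to invariant tori of $H^{1/2}$, but give no bound on stronger norms. A central question for these equations is how fast energy can travel to high frequencies. Generic smooth solutions of the cubic Szeg\H{o} equation grow faster than any polynomial along a sequence of times \cite{GG4}. Exponential growth was found by Xu \cite{Xu} for a linear perturbation of this equation, by Thirouin \cite{Th} for a quadratic variant, and recently by Chen \cite{Ch} for the defocusing cubic half-wave equation.

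All these cascades take an infinite time. For cubic nonlinearities this is forced by the logarithmic inequality of Brezis and Gallou\"et \cite{BG}, see \cite{GG1,GG3}. Ozawa and Visciglia \cite{OV} extended global regularity to the defocusing half-wave equation on the line with nonlinearity $|u|^3u$. For higher degrees these arguments lose too many powers of the logarithm. Our purpose is to show that global regularity can then be false.

\subsection{Blow-up in finite time}
The main result is the following.

\begin{theorem}\label{main}
Let $P_0$ be any real polynomial. There exist $\alpha,\beta>0$, even integers $d_2>d_1>\deg P_0$, and a real polynomial $P_1$ of degree $d_2$, vanishing to order $d_1$ at the origin, such that
\begin{equation}\label{defoc}
P_1(u)\ge|u|^{d_1}+|u|^{d_2}\ ,\qquad \re\big(\overline u\,\nabla P_1(u)\big)\ge|u|^{d_1}+|u|^{d_2}\ ,
\end{equation}
and such that the following holds for $P=P_0+\e P_1$, for every $\e>0$.

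Given $u_*\in H^{1/2}(\T)$ and $\tau>0$, there exists $u_0\in C^\infty(\T)$ with $\Vert u_0-u_*\Vert_{H^{1/2}}<\tau$, such that the solution of (\ref{HW}) with datum $u_0$ has a maximal time of existence $T<\tau$. This solution is bounded in $H^{1/2}$ and, as $t\to T$,
\begin{equation}\label{rates}
\Vert u(t)\Vert_{L^\infty}\sim\frac{c_1}{(T-t)^{\alpha}}\ ,\qquad
\log\Vert u(t)\Vert_{H^s}\sim\frac{c_2\,(s-\frac12)}{(T-t)^{\beta}}\ ,\quad \tfrac12<s\le1\ ,
\end{equation}
where $c_1,c_2>0$ depend only on $P$. The same holds for (\ref{SZ}), with $u_*=\Pi u_*$ and $u_0=\Pi u_0$.
\end{theorem}

The choice $P_0=\frac14|u|^4$ shows that the global theory of the cubic equations does not survive small defocusing perturbations.

\begin{corollary}
There is a polynomial $P_1$ satisfying (\ref{defoc}), with $d_1>4$, such that for every $\e>0$ each of the equations
$$i\partial_tu-|D|u=|u|^2u+\e\nabla P_1(u)\ ,\qquad i\partial_tu=\Pi\big(|u|^2u+\e\nabla P_1(u)\big)$$
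has smooth solutions of arbitrarily small energy which blow up in finite time. In no nonempty open subset of the energy space do the smooth data have a common time of existence.
\end{corollary}

We know of no earlier example of blow-up with bounded $H^{1/2}$ norm for (\ref{HW}) or (\ref{SZ}). In the blow-up solutions of the focusing half-wave equation \cite{KLR,Pa}, it is this norm which diverges. The defocusing blow-up theorems of Tao \cite{Ta} and of Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} concern energy-supercritical equations.

As in \cite{Ta}, the potential is designed for the purpose. It has a large degree and is not invariant under $u\mapsto e^{i\theta}u$, so the theorem does not decide the case of the pure powers $|u|^{p-1}u$. Also, our data are large in $L^\infty$, and we do not claim that the blow-up is stable.

\subsection{The mechanism}
A potential $\re u^d$ is harmonic, and only contributes a constant to (\ref{SZ}). We use such terms to make $P_1$ positive. The dynamics comes from a term
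$$\Phi(u)=X^ag(X^bY)\ ,$$
where $g$ is close to $Y^3/3$ but very flat at $0$. Near a large real value $A$, this term supports a bubble of height $A^{-b}$, whose width $\ell$ shrinks at the exponential rate $A^{a+2b}$. Since $\Phi$ depends on $X$, the bubble leaves a thin trail along the real axis of the $u$-plane. The trail is frozen because $g$ is flat. It costs little energy, but it raises $A$, which in turn accelerates the bubble. An exact virial identity shows that $A'$ is of order $A^{a-1}$.

Several ingredients have precedents. The explicit bubble from which we start is a counterpart on the line of the rational trajectories of \cite{Xu,Th}. Factoring out the square of a Blaschke product in the linearized equation is also used in \cite{Ch}. The virial identity rests on Cotlar's formula, as does the solution of the Constantin--Lax--Majda equation \cite{CLM}. The homogeneous $H^1$ norm plays the role of the exponential weights of Pego and Weinstein \cite{PW}. Unstable directions are treated by Brouwer's theorem, as in \cite{CMM}.

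\subsection{Organization of the paper}
Section \ref{preli} contains the virial identity, a transfer from the circle to the line, and a bound on the negative frequencies. The polynomial $g$ and its bubbles are constructed in Section \ref{bubbles}. In Section \ref{reduced} we define $P_1$ and derive a reduced equation on the line. Section \ref{dynamics} controls the solutions which stay close to a bubble, and Section \ref{end} completes the proof of Theorem \ref{main}.

\section{Preliminaries}\label{preli}

On the circle, we set $u_+=\Pi u$ and $u_-=u-\Pi u$. On the line, we set
$$\H f(x)=\frac1\pi\,{\rm p.v.}\!\int\frac{f(y)}{x-y}\,dy\ ,\qquad \Pi_\R=\frac12(I+i\H)\ .$$
These operators commute with dilations, and are bounded on $H^1$ and on $L^p$, $1<p<\infty$.

\subsection{A virial identity}

\begin{Lemma}\label{virial}
Let $U$ be a $C^1$ curve in $H^1(\R)$, let $\Phi$ be a real polynomial, and let $\chi(t,x)$ be a real cut-off function in $x$, of class $C^1$ in $t$. Set $f=f_1+if_2=\chi\nabla\Phi(U)$, and assume that $\partial_tU=\Pi_\R(-if)+\RR$. Then $A(t)=\re U(t,0)$ and $J(t)=\H(\chi\Phi(U))(t,0)$ satisfy
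\begin{align*}
A'&=\tfrac12(\H f_1+f_2)+\re\RR\ ,\\
J'&=\tfrac14\big((\H f_1)^2+(\H f_2)^2-|f|^2\big)+\H\big(\Phi(U)\partial_t\chi+\re(\overline f\,\RR)\big)\ ,
\end{align*}
where the right hand sides are evaluated at $x=0$.
\end{Lemma}

\begin{proof}
We have $2\Pi_\R(-if)=(f_2+\H f_1)+i(\H f_2-f_1)$. This gives the first formula, and
$$\partial_t(\chi\Phi(U))=\tfrac12(f_1\H f_1+f_2\H f_2)+\Phi(U)\partial_t\chi+\re(\overline f\,\RR)\ .$$
We conclude by Cotlar's formula $2\H(f_j\H f_j)=(\H f_j)^2-f_j^2$.
\end{proof}

\begin{remark}
The same computation applies to $\Phi=e^XY^3$, $\chi=1$, $\RR=0$. If $U(-x)=\overline{U(x)}$, it gives exactly $J'=J^2/4$, hence blow-up as soon as $J(0)>0$. Equation (\ref{HW}) has no such symmetry, and much of the work below consists in recovering it approximately.
\end{remark}

\subsection{From the circle to the line}
Let $q(x)=(e^{ix}-1)/(ix)$. The Fourier transform of $q$ is supported in $[0,1]$, so that
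\begin{equation}\label{inter}
\Pi_\R(qf)=q\,\Pi f\ ,\qquad f\in L^2(\T)\ .
\end{equation}
Also $q(0)=1$, and $|q|\ge2/\pi$ on $[-\pi,\pi]$. Let $f\in H^1(\R)$ be supported in $\{|x|\le r\}$, let $f^{\rm per}$ be its periodization, and let $\ell\le r\le1$. Then
\begin{equation}\label{per}
\Vert(qf^{\rm per}-f)(\ell\,\cdot)\Vert_{H^1}\lesssim r\,\Vert f(\ell\,\cdot)\Vert_{H^1}\ .
\end{equation}
Indeed, for $|x|\le1$ and $n\in\Z$, we have $|q(x+2\pi n)-\delta_{n0}|\lesssim|x|/\langle n\rangle$ and $|q'(x+2\pi n)|\lesssim1/\langle n\rangle$.

For $0<\ell\le\frac12$ we use, on $\T$ and on $\R$, the norm
$$|f|_\ell=\Vert f\Vert_{L^\infty}+\ell^{1/2}\Vert f'\Vert_{L^2}\ .$$
For periodic $f$ we have $|qf|_\ell\lesssim|f|_\ell$. On the line, $|\Pi_\R f|_\ell\lesssim\Vert f(\ell\,\cdot)\Vert_{H^1}$. Splitting a Fourier series at the frequency $1/\ell$ gives the Brezis--Gallou\"et inequality
\begin{equation}\label{BG}
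\sum_n|\hat f(n)|\lesssim\Big(\log\frac1\ell\Big)^{1/2}\Vert f\Vert_{H^{1/2}}+\ell^{1/2}\Vert f\Vert_{H^1}\ .
\end{equation}

\subsection{The negative frequencies}
Let $P=P_0+\e P_1$. Replacing $u(t,x)$ by $u(t/\e,x+t/\e)$, we turn (\ref{HW}) into
\begin{equation}\label{moving}
\partial_tu=v\,\partial_xu_-+F(u)\ ,\qquad v=2/\e\ ,\quad F=-i\nabla(P_0/\e+P_1)\ .
\end{equation}
In particular $\partial_tu_+=\Pi F(u)$. After the same change of time, (\ref{SZ}) is this last equation with $u_-=0$. The next lemma is the only place where the equation for $u_-$ is used, so both cases will be treated together.

\begin{Lemma}\label{negative}
For every $E>0$ there exist $T_0,C>0$ with the following property. Let $u$ be a smooth solution of (\ref{moving}) on $[0,t_1]$, $t_1\le T_0$, such that $\sup_t\Vert u(t)\Vert_{H^{1/2}}\le E$ and $\Vert u_-(0)\Vert_{W^{1,8}}\le E$. Then
$$\sup_t\big(\Vert u_-(t)\Vert_{W^{1,8}}+\Vert\partial_tu_-(t)\Vert_{L^8}\big)+\sup_x\Vert\partial_tu_-(\cdot,x)\Vert_{L^8(0,t_1)}\le C\ .$$
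\end{Lemma}

\begin{proof}
By the Sobolev inequality, $u$, $F(u)$, $\Pi F(u)$ and $dF(u)$ are bounded in every $L^p(\T)$, $p<\infty$. The function $z=\partial_tu_-$ satisfies $\Vert z(0)\Vert_{L^8}\lesssim1$ and
$$(\partial_t-v\partial_x)z=f:=(I-\Pi)\big(dF(u)(\Pi F(u)+z)\big)\ .$$
Set $n(t)=\sup_{t'\le t}\Vert z(t')\Vert_{L^8}+\sup_x\Vert z(\cdot,x)\Vert_{L^8(0,t)}$, for $t\le1$. Integration along the characteristics and Minkowski's inequality give
$$n(t)\lesssim1+t^{7/8}\Vert f\Vert_{L^8((0,t)\times\T)}\ .$$
Since $\partial_tu=\Pi F(u)+z$, the function $\sup_{t'\le t}|u(t',x)|$ is $O(1+n(t))$ in every $L^p(\T)$, $p<\infty$. We estimate $dF(u)$ in $L^8_xL^\infty_t$ and $z$ in $L^\infty_xL^8_t$, and obtain
$$n(t)\lesssim1+t^{7/8}(1+n(t))^{1+\deg F}\ .$$
By continuity, $n$ is bounded on a fixed interval $[0,T_0]$. Finally, $v\partial_xu_-=z-(I-\Pi)F(u)$.
\end{proof}

\section{The self-similar bubbles}\label{bubbles}

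If $g$ is a real odd function, the equation $\partial_tU=\Pi_\R g'(\im U)$ reads $\partial_tY=\frac12\H g'(Y)$ for $Y=\im U$. Set $\D=\xi\partial_\xi$. Then $Y=Q(e^{t/\gamma}x)$ is a solution if
\begin{equation}\label{profile}
\D Q=\frac\gamma2\,\H g'(Q)\ .
\end{equation}

Let $\E$ be the space of real functions $w$ on $\R$ with $w'\in L^2$, normed by
$$\Vert w\Vert=|w(0)|+\Vert w'\Vert_{L^2}\ .$$
We have $|w(\xi)|\lesssim\langle\xi\rangle^{1/2}\Vert w\Vert$, and $C_c^\infty$ is dense in $\E$. The operator $-\D$ generates the group of dilations on $\E$. Let $\Y$ be the space of real odd functions $W$ such that $\cosh(3y/4)W(e^y)\in H^1(\R_y)$. Then $\Y\subset H^1(\R)$, $|W(\xi)|\lesssim\langle\xi\rangle^{-3/4}\Vert W\Vert_\Y$, and
\begin{equation}\label{mult}
\Vert\H(Ww)\Vert\lesssim\Vert Ww\Vert_{L^8}+\Vert(Ww)'\Vert_{L^2}\lesssim\Vert W\Vert_\Y\Vert w\Vert\ .
\end{equation}

This section is devoted to the following statement.

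\begin{proposition}\label{bubble}
For every odd integer $m\ge3$, there exist an odd polynomial $g$ divisible by $Y^m$, and a $C^1$ curve $\gamma\mapsto Q_\gamma\in\Y$ of solutions of (\ref{profile}), defined near $\gamma=1$, with the following properties.
\begin{enumerate}
\item The functions $j(\gamma)=\H(g(Q_\gamma))(0)$ and $r(\gamma)=\H(Q_\gamma g'(Q_\gamma))(0)$ satisfy
$$j(1)>0\ ,\quad j'(1)<0\ ,\quad (r/j)'(1)>0\ ,\quad r(1)/j(1)\in(3,4)\cap{\mathbb Q}\ .$$
\item Let $Mw=\frac12\H(g''(Q_1)w)$ and $L=-\D+M$. The odd and even parts of $\E$ split as $\E_c\oplus\E_o$ and $\E_s\oplus\E_u$, into closed subspaces invariant under the group $e^{\sigma L}$. The space $\E_c$ has the basis $\D Q_1$, $\partial_\gamma Q_\gamma|_{\gamma=1}$, and $\E_u$ has finite positive dimension. As $\sigma\to+\infty$, $e^{\sigma L}$ decays exponentially on $\E_o\oplus\E_s$, and $e^{-\sigma L}$ decays exponentially on $\E_u$.
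\end{enumerate}
\end{proposition}

The proof has four steps. We first solve the case $g=Y^3/3$ explicitly, and then continue the solution in $g$. Next we show that flattening $g$ at the origin removes a neutral mode. Finally we approximate $g$ by a polynomial.

\subsection{The cubic potential}
Let $g_0=Y^3/3$. Equation (\ref{profile}) with $\gamma=1$ is solved by
$$Q=-\frac{4\xi}{1+\xi^2}=\im W_0\ ,\qquad W_0=-\frac{4i}{\xi+i}\ .$$
The linearized operator is $L_0=-\D+\H(Q\,\cdot)$. Set
$$B=\frac{\xi-i}{\xi+i}\ ,\qquad \psi=\re B^2=1-\frac{8\xi^2}{(1+\xi^2)^2}\ .$$

\begin{Lemma}\label{cubic}
There is a decomposition, invariant under $e^{\sigma L_0}$,
$$\E={\rm span}(Q,\D Q)\oplus\R\psi\oplus{\rm span}(Q',\re W_0)\oplus\E'\ .$$
We have $L_0Q=\D Q$ and $L_0\D Q=L_0\psi=0$. The only eigenvalue of $L_0$ on the third space is $1$, and $e^{\sigma L_0}=O(e^{-\sigma/2})$ on $\E'$ for $\sigma\geq 0$. Let $\Lambda(w)$ be the coefficient of $\psi$ in $w$. If $f\in L^8\cap\E$ and $f(0)=0$, then
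\begin{equation}\label{Lambda}
\Lambda(\H f)=-\frac1\pi\int f\psi\,\frac{d\xi}\xi\ .
\end{equation}
\end{Lemma}

\begin{proof}
Let $\X$ be the space of functions $W$ with $W'\in\Pi_\R L^2$. They extend holomorphically to the upper half-plane. The map $W\mapsto\im W$ sends $\X$ onto $\E$, with kernel $\R$. It intertwines $L_0$ with
\begin{align*}
{\bf L}W&=-\D W+\Pi_\R(2Q\,\im W)\\
&=-\D W+\frac{4i\xi}{1+\xi^2}W-\frac{2iW(i)}{\xi-i}-\frac{2i\overline{W(i)}}{\xi+i}\ .
\end{align*}
The second line follows from $Q=-2(\xi-i)^{-1}-2(\xi+i)^{-1}$, by taking principal parts.

Let ${\mathcal K}$ be the complex span of $(\xi+i)^{-1}$ and $(\xi+i)^{-2}$. Matching the jet of order one at $i$, we see that $\X={\mathcal K}\oplus B^2\X$. Since $B'/B=2i/(1+\xi^2)$,
$${\bf L}(B^2\varphi)=-B^2\D\varphi\ .$$
The group $\varphi\mapsto\varphi(e^{-\sigma}\cdot)$ fixes the constants, and multiplies $\Vert\varphi'\Vert_{L^2}$ by $e^{-\sigma/2}$. A real basis of ${\mathcal K}$ is $W_0,\D W_0,W_0',iW_0$, and partial fractions give
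$${\bf L}W_0=\D W_0\ ,\quad {\bf L}\D W_0=0\ ,\quad {\bf L}W_0'=W_0'\ ,\quad {\bf L}(iW_0)=iW_0+W_0'\ .$$
Since $1=B^2+\D W_0$, the decomposition follows, with $\E'=\{\im(B^2\varphi):\varphi\in\X,\ \varphi(0)=0\}$.

If $W-B^2\varphi\in{\mathcal K}$, then $\Lambda(\im W)=\im\varphi(0)$. For $W=2\Pi_\R f$ we have $\varphi=2\Pi_\R(\overline B^2f)$, because $\Pi_\R$ vanishes on $\overline B^2{\mathcal K}$. This gives (\ref{Lambda}).
\end{proof}

\subsection{Continuation of the bubble}
Let $K(y)=\frac1\pi\log\coth\frac{|y|}2$. Its derivative is $-1/(\pi\sinh y)$, so that for even $f$,
$$\H f(e^y)=-\partial_y\big(K*f(e^{\,\cdot})\big)(y)\ .$$
Hence an odd function, given by $-Z(y)$ at $\xi=e^y$, solves (\ref{profile}) if
\begin{equation}\label{fixed}
Z=\frac\gamma2\,K*g'(Z)\ .
\end{equation}
For $g=g_0$ and $\gamma=1$, the function $Q$ corresponds to the solution $Z_0=2/\cosh y$.

The Fourier transform of $K$ is $\tanh(\pi k/2)/k$, which is holomorphic for $|\im k|<1$. So convolution by $K$ maps $L^2$ to $H^1$, both with the weight $\cosh(3y/4)$. We consider (\ref{fixed}) for even $Z$ near $Z_0$ in this weighted $H^1$ space, and for odd $g\in C^2([-3,3])$ with $g'(0)=0$. It is a $C^1$ equation in $(Z,\gamma,g)$. Its differential in $Z$ at $(Z_0,1,g_0)$ is $z\mapsto z-K*(Z_0z)$, a compact perturbation of the identity. An element of the kernel yields an odd element of $\ker L_0$, which is a multiple of $\D Q$ by Lemma \ref{cubic}. As $Z_0'$ is odd in $y$, the kernel is trivial.

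The implicit function theorem thus gives a solution $Q_\gamma\in\Y$ for $(\gamma,g)$ near $(1,g_0)$, which is a $C^1$ function of $(\gamma,g)$. In terms of $Z$,
\begin{equation}\label{jr}
j=\frac2\pi\int g(Z)\,dy\ ,\qquad r=\frac2\pi\int Zg'(Z)\,dy\ .
\end{equation}
For $g=g_0$ we have $Q_\gamma=Q/\gamma$, so $j>0$, $j'<0$ and $r=3j$. The first two inequalities persist for $g$ near $g_0$.

Now assume that $g\in C^3$, and that $g''(Q_1)$ is close to $2Q$ in $\Y$. By (\ref{mult}), $e^L$ is close to $e^{L_0}$ in operator norm. Both operators preserve parity. By Lemma \ref{cubic}, $e^L$ has the following Riesz subspaces, outside which its spectral radius is less than $1$.
\begin{itemize}
\item An odd plane, with eigenvalues near $1$. Differentiating (\ref{profile}) with respect to dilations and to $\gamma$ gives $L\D Q_1=0$ and $L\partial_\gamma Q_\gamma|_{\gamma=1}=-\D Q_1$. These two vectors are close to $\D Q$ and $-Q$, so they span this plane.
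\item An even plane, with eigenvalues near $e$.
\item An even line close to $\R\psi$, on which $L$ has a small real eigenvalue $\lambda$.
\end{itemize}
Property (2) of Proposition \ref{bubble} therefore holds as soon as $\lambda\ne0$. The line is put in $\E_s$ or in $\E_u$ according to the sign of $\lambda$.

\subsection{The neutral even mode}
Let $\theta$ be a smooth even function, nondecreasing on $\R_+$, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. For small $\vartheta>0$, set
$$g_\vartheta(Y)=\tfrac13Y^3\theta(Y/\vartheta)\ .$$
As $\vartheta\to0$, $g_\vartheta$ tends to $g_0$ in $C^2$ and is bounded in $C^3$. Let $Q^\vartheta$, $Z_\vartheta$ be the corresponding solution for $\gamma=1$. The function $(g_\vartheta'-g_0')(Z_0)$ is $O(Z_0^2)$ and vanishes where $Z_0\ge\vartheta$. Its weighted $L^2$ norm is $O(\vartheta^{5/4})$, hence
\begin{equation}\label{close}
\Vert Q^\vartheta-Q\Vert_\Y\lesssim\vartheta^{5/4}\ .
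\end{equation}
By dominated convergence, $g_\vartheta''(Q^\vartheta)\to2Q$ in $\Y$. So the above splitting applies, and defines an eigenvalue $\lambda_\vartheta$.

\begin{Lemma}\label{nonzero}
If $\vartheta$ is small enough, $\lambda_\vartheta\ne0$.
\end{Lemma}

\begin{proof}
Assume that $\lambda_\vartheta=0$ along a sequence $\vartheta\to0$. We get even functions $\psi_\vartheta\to\psi$ in $\E$, with $\D\psi_\vartheta=\frac12\H(g''_\vartheta(Q^\vartheta)\psi_\vartheta)$. By (\ref{mult}), $\D\psi_\vartheta\to\D\psi$ in $L^8$. Integrating from $\xi=\pm1$, we see that $\psi_\vartheta\to\psi$ uniformly on $\R$. Since $\Lambda\circ L_0=0$, formula (\ref{Lambda}) gives
$$\int\big(g_\vartheta''(Z_\vartheta)-2Z_0\big)(y)\,(\psi_\vartheta\psi)(e^y)\,dy=0\ .$$
The functions $g_\vartheta''$ are uniformly Lipschitz. By (\ref{close}), we may replace $Z_\vartheta$ by $Z_0$ with an error $O(\vartheta^{5/4})$.

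Now $g_\vartheta''(Z_0)-2Z_0=\vartheta\,\tilde g''(Z_0/\vartheta)$, where $\tilde g=\frac13Y^3(\theta-1)$. As $y\to\pm\infty$, we have $Z_0\sim4e^{-|y|}$ and $\psi(e^y)\to1$. Dividing by $\vartheta$ and passing to the limit, we obtain
$$0=\int_0^\infty\tilde g''(Y)\,\frac{dY}Y=\frac23\int_0^\infty(\theta(Y)-1)\,dY<0\ ,$$
a contradiction.
\end{proof}

\subsection{The choice of the polynomial}
Let $\varrho(\vartheta)$ be the ratio $r(1)/j(1)$ for $g=g_\vartheta$. It tends to $3$ as $\vartheta\to0$. Since $g_\vartheta'\ge0$, (\ref{fixed}) gives $Z_\vartheta>0$. On $\R_+$, the function $Yg_\vartheta'-3g_\vartheta$ is nonnegative, and it is positive at some values taken by $Z_\vartheta$. Hence $\varrho(\vartheta)>3$ by (\ref{jr}).

By scaling and uniqueness, the solution of (\ref{fixed}) for $(\gamma,g_\vartheta)$ is $Z_{\gamma\vartheta}/\gamma$. So $(r/j)(\gamma)=\varrho(\gamma\vartheta)$, and $\varrho$ is $C^1$. There are therefore arbitrarily small $\vartheta$ with $\varrho'(\vartheta)>0$. We fix one of them. Then $g_\vartheta$ has properties (1) and (2), except perhaps the rationality of $r(1)/j(1)$.

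These properties are open for the $C^3([-3,3])$ topology. The function $g_\vartheta/Y^m$ is smooth and even, so by the Weierstrass theorem they hold for some odd polynomial $g$ divisible by $Y^m$. Since $(r/j)'(1)>0$, there are numbers $\gamma_*$ arbitrarily close to $1$ such that $(r/j)(\gamma_*)$ is rational. Replacing $g$ by $\gamma_*g$ completes the proof of Proposition \ref{bubble}.\qed

\medskip
From now on, we use equivalent norms on $\E_o$ and $\E_s$ for which $\Vert e^{\sigma L}\Vert\le e^{-c\sigma}$ for $\sigma\ge0$. We also use a Euclidean norm $|\cdot|$ on $\E_u$ for which $(Lw,w)\ge c|w|^2$. Here $c>0$.

\section{The reduced equation}\label{reduced}

\subsection{The potential}
Let $g$ be given by Proposition \ref{bubble} with $m=1001$. Let $d_0=\max(\deg P_0,1)$. Choose an integer $k\ge d_0+2$ such that
\begin{equation}\label{ab}
b=100k\ ,\qquad a=b\,r(1)/j(1)
\end{equation}
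are integers. Thus $3b<a<4b$. We set
$$\Phi(u)=X^ag(X^bY)\ .$$
For even $d$ and large $C_d$, the homogeneous polynomial $P^{(d)}=\re u^d+C_dY^d$ is positive on the unit circle. Take $d_1=b$, take an even integer $d_2\ge\deg\Phi$, and define
$$P_1=\Phi+C\big(P^{(d_1)}+P^{(d_2)}\big)\ .$$
All the monomials of $\Phi$ have degree between $d_1$ and $d_2$. By Euler's identity, (\ref{defoc}) holds if $C$ is large.

Evaluation at $0$ is unbounded on $H^{1/2}$ and on $\Pi H^{1/2}$. By density, it suffices to prove Theorem \ref{main} when $u_*$ is smooth and $u_*(0)=0$. We fix such a function, and we fix $\e$. Define the \emph{tame set}
$$\TT=\{|u|\le\Vert u_*\Vert_{L^\infty}+3\}\cup\{X\ge1,\ |Y|\le X^{-b-k}\}\subset\C\ .$$
In the region $X\ge1$, $|Y|\le2X^{-b-k}$, the first derivatives of $\Phi$ are $O(X^{a+b-k(m-1)})$, and the second ones are $O(X^{a+2b-k(m-2)})$. Since $a+2b<600k$, a cut-off in $X^{b+k}Y$ shows that $-i\nabla\Phi$ coincides on $\TT$ with a bounded Lipschitz function $G$ on $\C$.

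\subsection{Trapped solutions}
We consider smooth solutions such that $\Vert u(0)-u_*\Vert_{H^{1/2}}\le1$ and $u_-(0)=(u_*)_-$. They are uniformly bounded in $H^{1/2}$, so Lemma \ref{negative} applies on a fixed interval $[0,T_0]$. We set
\begin{gather*}
\rho(t)=|u_+(t,0)|^{-8b}\ ,\qquad \mu(t)=\sum_{n<0}\hat u(t,n)e^{n\rho(t)}\ ,\\
U=q\,(u_++\mu)\in\Pi_\R H^1\ ,\qquad A(t)=\re U(t,0)\ .
\end{gather*}
The number $\mu(t)$ is a substitute for $u_-(t,0)$ whose derivative can be bounded pointwise.

Let ${\mathcal P}$ be the projector onto $\E_c$ along the three other subspaces. The operator ${\mathcal P}\D={\mathcal P}M-L{\mathcal P}$ extends boundedly to $\E$. Hence $(\lambda,\gamma,\eta)\mapsto{\mathcal P}(\eta(\lambda\,\cdot)-Q_\gamma)$ is a $C^1$ map, and its differential in $(\lambda,\gamma)$ at $(1,1,Q_1)$ is invertible. As long as a dilate of $A^b\im U(t)$ stays near $Q_1$ in $\E$, the implicit function theorem gives $C^1$ functions $\ell(t),\gamma(t)$ such that
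\begin{equation}\label{decomp}
\eta(t,\xi):=A^b\,\im U(t,\ell\xi)=Q_\gamma+w\ ,\qquad w=w_o+w_s+w_u\in\E_o\oplus\E_s\oplus\E_u\ .
\end{equation}
They depend continuously on the solution. We put
$$S=\log\frac1\ell\ ,\qquad N=A^k\ ,\qquad R=N^2\ ,\qquad \delta=A^{-b-1}\ .$$
Notice that $A^b=N^{100}$.

Let $\kappa$ be small and $A_0$ be large. We say that $u$ is \emph{trapped} on $[0,t_1]$ if (\ref{decomp}) holds on this interval, together with
\begin{itemize}
\item[(T1)] $t\le T_0$, $\ A\ge A_0/2$, $\ A^{2b+1}\le S\le A^{2b+3}$, $\ |\gamma-1|\le\kappa$;
\item[(T2)] $\Vert w_o\Vert\le N^{-10}$, $\ \Vert w_s\Vert\le A^{-2b}$;
\item[(T3)] $u(t,x)\in\TT$ and $|u(t,x)|\le2A$ for $R\ell\le|x|\le\pi$;
\item[(T4)] $|w_u|\le A^{-2b}$.
\end{itemize}
Implicit constants will be independent of $\kappa$, $A_0$, $t$ and of the trapped solution. The notation $o(1)$ refers to $A\to\infty$. By (T1), $\ell$ is smaller than any negative power of $A$ or of $S$.

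Let $\chi_0$ be a smooth even function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set $\chi_R(\xi)=\chi_0(\xi/R)$ and $\chi(t,x)=\chi_R(x/\ell)$. For $\eta\in\E$, let $V[\eta]$ be the element of $\X$ with imaginary part $\eta$ whose real part vanishes at $0$. With $V=V[\eta]=V_1+iV_2$, we have
$$U(t,\ell\xi)=A+A^{-b}V\ ,\qquad \Phi(U)=A^ah(V)\ ,\qquad \nabla\Phi(U)=A^{a+b}\nabla h(V)\ ,$$
where
$$h(V)=(1+\delta V_1)^a\,g\big((1+\delta V_1)^bV_2\big)\ .$$
The polynomial $h$ is odd in $V_2$ and divisible by $V_2^m$. Moreover $h-g(V_2)$ is $\delta$ times a polynomial in $(\delta,V)$.

The function $V[Q_\gamma]$ is bounded, and $|V[w](\xi)|\lesssim\langle\xi\rangle^{1/2}\Vert w\Vert$. So $\Vert w\Vert\lesssim N^{-10}$ implies that $\Vert V'\Vert_{L^2}\lesssim1$ and that, for $|\xi|\le2R$,
\begin{equation}\label{core}
|V|\lesssim1\ ,\qquad |\eta-Q_\gamma|\lesssim N^{-9}\ ,\qquad |\eta|\lesssim\langle\xi\rangle^{-3/4}\ .
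\end{equation}
In particular,
\begin{equation}\label{hbounds}
\Vert\chi_R\nabla h(V)\Vert_{H^1\cap L^1}\lesssim1\ ,\qquad
\Vert(h,\nabla h)(V)\Vert_{H^1(R/4\le|\xi|\le2R)}\lesssim N^{-1000}\ .
\end{equation}

\subsection{Reduction to the line}

\begin{proposition}\label{reduction}
On a trapped interval,
\begin{equation}\label{redeq}
\partial_tU=\Pi_\R\big(-i\chi\nabla\Phi(U)\big)+\RR\ ,\qquad |\RR|_\ell\lesssim A^bN\ .
\end{equation}
Moreover $\Vert u\Vert_{L^\infty}\lesssim A$, $\Vert u\Vert_{H^1}\lesssim\ell^{-1/2}$, $|\mu'|\lesssim A^b$, $|A'|\lesssim A^{a+b}$, and
\begin{equation}\label{uU}
\Vert(u-U)(t,\ell\,\cdot)\Vert_{H^1(|\xi|\le2R)}\lesssim A^{-7b}N\ .
\end{equation}
\end{proposition}

\begin{proof}
Since $\mu$ is bounded, $\rho\asymp A^{-8b}$. The Poisson kernel at distance $\rho$ from the circle is $O(\rho^{-1/8})$ in $L^{8/7}$. Lemma \ref{negative} therefore gives
\begin{equation}\label{mu}
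|\mu-u_-(t,0)|\lesssim\rho^{7/8}\lesssim A^{-7b}\ ,\qquad |\mu'|\lesssim A^b(1+|\rho'|)\ .
\end{equation}
On $[-\pi,\pi]$ we have $u-U=u_--\mu+(1/q-1)U$, and (\ref{uU}) follows. With (\ref{core}) and (T3), this shows that $|u|\lesssim A$ and $|\im u|\lesssim1$ on $\T$. The bound in $H^1$ follows from $\Vert\partial_xU\Vert_{L^2}\lesssim A^{-b}\ell^{-1/2}$.

By (T3), on $[-\pi,\pi]$,
$$F(u)=-i\chi\nabla\Phi(u)+f+c'\,\overline u^{\,d_1-1}+c''\,\overline u^{\,d_2-1}\ .$$
Here $c',c''$ are constants, and $f$ is the sum of $(1-\chi)G(u)$, of $-i\nabla P_0(u)/\e$, and of a polynomial in $\im u$. We estimate the contribution of each term to $q\Pi F(u)$.

By (\ref{uU}), replacing $u$ by $U$ in the first term produces an error $O(A^{a+b}A^{-6b}N)=O(1)$ in $H^1(\R_\xi)$. By (\ref{inter}), (\ref{per}) and (\ref{hbounds}), the contribution of this term is $\Pi_\R(-i\chi\nabla\Phi(U))$, up to $O(1)$ for the norm $|\cdot|_\ell$.

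Lipschitz functions act on $H^{1/2}$ and on $H^1$, the function $G$ is bounded, and $\chi$ is bounded in $H^{1/2}\cap L^\infty$. Hence $\Vert f\Vert_{H^{1/2}}+\ell^{1/2}\Vert f\Vert_{H^1}\lesssim A^{d_0}$. By (\ref{BG}),
$$|\Pi f|_\ell\lesssim A^{d_0}S^{1/2}\le A^bN\ .$$

The last two terms are linear combinations of products $\overline{\varphi_1}\varphi_2$, where $\varphi_1$ is a power of $u_+$ and $\varphi_2$ is a power of $\overline{u_-}$. Both functions have nonnegative frequencies. The first is bounded in $L^2$, and the second in $H^1$ by Lemma \ref{negative}. Hardy's inequality for series gives
$$\Vert\Pi(\overline{\varphi_1}\varphi_2)\Vert_{L^\infty}\le\sum_{n\ge0}|\hat\varphi_1(n)|\sum_{n'\ge n}|\hat\varphi_2(n')|\lesssim\Vert\varphi_1\Vert_{L^2}\Vert\varphi_2\Vert_{H^1}\lesssim1\ .$$
Also, by (\ref{BG}) applied to $u_+$,
$$\Vert\Pi(\overline{\varphi_1}\varphi_2)\Vert_{H^1}\le\Vert\varphi_2\Vert_{H^1}\sum_n|\hat\varphi_1(n)|\lesssim S^{d_2/2}\lesssim\ell^{-1/2}\ .$$
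So these terms contribute $O(1)$.

In particular $|\partial_tu_+(t,0)|\lesssim A^{a+b}$, whence $|\rho'|\lesssim1$. By (\ref{mu}), $|\mu'|\lesssim A^b$. Since $\partial_tU=q\Pi F(u)+q\mu'$, we obtain (\ref{redeq}), and then the bound on $A'$.
\end{proof}

\section{The dynamics of trapped solutions}\label{dynamics}

We first define a finite dimensional family of data. We then improve (T2), (T1) and (T3), in this order. The constant $\kappa$ is chosen small first, and $A_0$ is chosen large afterwards.

\subsection{The initial data}
Let $N_0,R_0,\delta_0$ correspond to $A=A_0$, and set $S_0=A_0^{2b+2}$, $\ell_0=e^{-S_0}$. The data are made of three pieces.
\begin{itemize}
\item An odd function $Q^\natural\in C_c^\infty$, supported in $\{|\xi|\le e^{A_0}\}$, with $\Vert Q^\natural-Q_1\Vert_{H^1}\le N_0^{-20}$. It exists because $Q_1\in\Y$.
\item An initial trail $\eta^{\rm tr}(\xi)=\pi\delta_0\,{\rm sgn}(\xi)\,\zeta(\log|\xi|)$. Here $\zeta$ is smooth, $0\le\zeta\le1$, $|\zeta'|\le2$, $\zeta$ is supported in $[0,S_0/2]$, and $\zeta=1$ on $[1,S_0/2-1]$.
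\item A linear map $\iota$ from $\E_u$ to the even functions of $C_c^\infty$, independent of $A_0$. We choose it so that both components of $\iota(p)-p$, in $\E_s$ and in $\E_u$, have norm at most $\frac14$ when $|p|\le2$.
\end{itemize}
For $p\in\E_u$ with $|p|\le2$, we set
\begin{equation}\label{data}
\eta_0=Q^\natural+\eta^{\rm tr}+A_0^{-2b}\iota(p)\ ,\quad f_0(x)=A_0^{-b}\eta_0(x/\ell_0)\ ,\quad u_0=u_*+2i\Pi f_0^{\rm per}\ .
\end{equation}

\begin{Lemma}\label{initial}
As $A_0\to\infty$, uniformly in $p$, $u_0\to u_*$ in $H^{1/2}$. At $t=0$, the decomposition (\ref{decomp}) holds with
\begin{gather*}
A=A_0+o(1)\ ,\qquad |\ell/\ell_0-1|+|\gamma-1|+\Vert w_o\Vert\lesssim N_0^{-20}\ ,\\
\Vert A^{2b}w_s\Vert\le\tfrac12\ ,\qquad |A^{2b}w_u-p|\le\tfrac12\ .
\end{gather*}
If $\ell_0^{1/2}\le|x|\le\pi$, then $u_0(x)=u_*(x)+o(1)$. If $R_0\ell_0/2\le|x|\le\ell_0^{1/2}$, then
$$-o(1)\le\re u_0(x)\le A_0+o(1)\ ,\qquad |\im u_0(x)|\lesssim A_0^{-b}N_0^{-3/2}\ .$$
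\end{Lemma}

\begin{proof}
The extension $\pi\delta_0\zeta(\log|z|)\cos(\arg z)$ of $\eta^{\rm tr}$ to the upper half-plane has Dirichlet integral $O(\delta_0^2S_0)=O(1)$. Hence $\eta_0$ is bounded in $\dot H^{1/2}$, and $u_0\to u_*$ in $H^{1/2}$.

For odd $f$, we have $-\H f(e^y)=\frac1\pi\,{\rm p.v.}\int f(e^{y'})(1+\coth(y'-y))\,dy'$. Therefore
$$-\H\eta^{\rm tr}(\xi)=2\delta_0\int_{\log|\xi|}^\infty\zeta(y)\,dy+O(\delta_0)\ .$$
At $\xi=0$ this equals $A_0^{b+1}+O(\delta_0)$. The Hilbert transforms of $Q^\natural$ and $\iota(p)$ are bounded. On $[-\pi,\pi]$,
$$2i\Pi f_0^{\rm per}=if_0-\H f_0+O(\Vert f_0\Vert_{L^1})\ ,$$
and $f_0$ is supported in $\{|x|\le\ell_0^{1/2}\}$. Since $u_*(0)=0$, the pointwise bounds follow.

Next, $U(0)=q\,((u_*)_++\mu(0))+2i\Pi_\R(qf_0^{\rm per})$. The first term is $O(A_0^{-8b})$ at $x=0$, and its derivative is bounded in $L^2$. In the second term we may replace $qf_0^{\rm per}$ by $f_0$, with an error $O(\ell_0^{1/4})$ in $H^1(\R_\xi)$, by (\ref{per}). Thus $A(0)=A_0+O(A_0^{-b})$ and, in $\E$,
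$$A(0)^b\,\im U(0,\ell_0\,\cdot)=(1+O(\delta_0))\,\eta_0+O(A_0^{-6b})\ .$$
Since $\Vert\eta^{\rm tr}\Vert\lesssim\delta_0$, this function is within $O(N_0^{-20})$ of $Q_1$. Its even part is $A_0^{-2b}(\iota(p)+o(1))$. The implicit function theorem gives the bounds on $\ell$ and $\gamma$. The bounds on $w$ follow, because $\D Q_1\in\E$ and because dilations preserve parity.
\end{proof}

In the rest of this section, $u$ is a solution with datum (\ref{data}), considered on an interval where it is trapped. We denote by $\omega$ any bound which can be made arbitrarily small by the choice of $\kappa$ and $A_0$. The even part of a function is indicated by the superscript ${\rm ev}$.

\subsection{The remainder}
Introduce the time $\sigma$ given by $d\sigma=A^{a+2b}dt$, and set $\nu=dS/d\sigma$. The imaginary part of (\ref{redeq}) reads
\begin{equation}\label{etaeq}
\partial_\sigma\eta=-\nu\D\eta+\NN(\eta)+b\,\frac{\partial_\sigma A}A\,\eta+A^{-a-b}\,\im\RR(t,\ell\,\cdot)\ ,
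\end{equation}
where
$$\NN(\eta)=\tfrac12\H\big(\chi_R\partial_2h(V[\eta])\big)-\tfrac12\chi_R\partial_1h(V[\eta])\ .$$
By Proposition \ref{reduction}, $|\partial_\sigma A|/A\lesssim\delta$, and the last term of (\ref{etaeq}) is $O(A^{-a}N)$ in $\E$. Recall that $A^{-a}N=o(A^{-2b})$.

\begin{Lemma}\label{nonlinear}
We have
\begin{gather*}
\Vert\NN(\eta)-\gamma^{-1}\D Q_\gamma-Mw\Vert\le\omega\Vert w\Vert+O(N^{-20})\ ,\\
\Vert\NN(\eta)^{\rm ev}-Mw^{\rm ev}\Vert\le\omega\Vert w^{\rm ev}\Vert\ .
\end{gather*}
\end{Lemma}

\begin{proof}
By (\ref{profile}), and since $g'$ vanishes to order $m-1$ at $0$,
$$\Vert\NN(Q_\gamma)-\gamma^{-1}\D Q_\gamma\Vert\lesssim\delta N+\Vert(1-\chi_R)g'(Q_\gamma)\Vert_{H^1}\lesssim N^{-20}\ .$$

Let $\tilde\eta$ be any function with $\Vert\tilde\eta-Q_\gamma\Vert\lesssim N^{-10}$. It satisfies (\ref{core}). On $\{|\xi|\le2R\}$, the Hessian of $h$ at $V[\tilde\eta]$ differs from ${\rm diag}(0,g''(Q_\gamma))$ by a matrix which is $O(N^{-9})$ in $L^\infty$, with derivative $O(N^{-9})$ in $L^2$. For $z\in\E$, the norm of $V[z]$ in $H^1(|\xi|\le2R)$ is $O(R\Vert z\Vert)$. With (\ref{mult}), we get, in operator norm on $\E$,
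$$\Vert d\NN(\tilde\eta)-M\Vert\lesssim N^{-7}+\Vert\chi_Rg''(Q_\gamma)-g''(Q_1)\Vert_\Y\le\omega\ .$$
The first inequality of the lemma follows from the mean value theorem.

Set $\eta^*(\xi)=-\eta(-\xi)$, so that $2\eta^{\rm ev}=\eta-\eta^*=2w^{\rm ev}$. We have $V[\eta^*](\xi)=\overline{V[\eta](-\xi)}$, and $h$ is odd in $V_2$. Hence $\NN(\eta^*)=\NN(\eta)^*$. The second inequality follows from the mean value theorem on the segment $[\eta^*,\eta]$.
\end{proof}

Equation (\ref{etaeq}) now becomes
\begin{gather*}
\partial_\sigma w+(\partial_\sigma\gamma)\,\partial_\gamma Q_\gamma+(\nu-\gamma^{-1})\D Q_\gamma=\nu Lw+(1-\nu)Mw+e\ ,\\
\Vert e\Vert\le\omega\Vert w\Vert+O(N^{-20})\ ,\qquad \Vert e^{\rm ev}\Vert\le\omega\Vert w^{\rm ev}\Vert+O(A^{-a}N)\ .
\end{gather*}
The function $w$ is continuous with values in $\E$, and this equation holds weakly. Applying ${\mathcal P}$, which annihilates $w$ and $Lw$, we obtain
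\begin{equation}\label{modul}
|\partial_\sigma\gamma|+|\nu-\gamma^{-1}|\le\omega\Vert w\Vert+O(N^{-20})\ .
\end{equation}
In particular $\frac12\le\nu\le2$, and we can use $S$ as a time variable. The two modulation terms are odd. Hence, in the sense of Duhamel's formula,
$$\frac{dw}{dS}=Lw+\tilde e\ ,\qquad \Vert\tilde e\Vert\le\omega N^{-10}\ ,\qquad \Vert\tilde e^{\,\rm ev}\Vert\le\omega A^{-2b}\ .$$
The weights $N^{10}$ and $A^{2b}$ have logarithmic derivatives $O(\delta)$ with respect to $S$. From Proposition \ref{bubble} and Lemma \ref{initial}, we conclude that
\begin{equation}\label{improved}
\Vert w_o\Vert\le\tfrac12N^{-10}\ ,\qquad \Vert w_s\Vert\le\tfrac34A^{-2b}\ ,
\end{equation}
and that
\begin{equation}\label{outgoing}
\frac d{dt}|A^{2b}w_u|^2>0\quad\text{whenever}\quad|A^{2b}w_u|=1\ .
\end{equation}

\subsection{The amplitude}
The above estimates do not determine the slow motion of $A$ and $\gamma$. We obtain it from the virial identity.

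\begin{Lemma}\label{amplitude}
We have $|\gamma-1|\le\kappa/2$ and
\begin{equation}\label{Aprime}
A'=\tfrac12\big(aj(\gamma)+br(\gamma)+o(1)\big)A^{a-1}\ .
\end{equation}
If $A$ tends to infinity, then $\gamma$ tends to $1$.
\end{Lemma}

\begin{proof}
We apply Lemma \ref{virial} to (\ref{redeq}), with $f(\ell\xi)=A^{a+b}\chi_R\nabla h(V)$. Let $I=\H f_1(0)$. Up to $\delta$ times a polynomial in $(\delta,V)$, the function $\delta^{-1}\partial_1h(V)$ equals $ag(\eta)+b\eta g'(\eta)$. By (\ref{core}), we may replace $\eta$ by $Q_\gamma$, and then $\chi_R$ by $1$, with errors $o(1)$ in $H^1$. The same applies to $h(V)$. Thus
\begin{equation}\label{JI}
J=A^a\big(j(\gamma)+o(1)\big)\ ,\qquad I=A^{a-1}\big(aj(\gamma)+br(\gamma)+o(1)\big)\ .
\end{equation}

Let us estimate the other terms. Since $|\eta(0)|\lesssim\Vert w^{\rm ev}\Vert\lesssim A^{-2b}$, we have $|f(0)|\lesssim A^{a-b}$. By Lemma \ref{nonlinear},
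$$|\H f_2(0)-f_1(0)|=2A^{a+b}|\NN(\eta)^{\rm ev}(0)|\lesssim A^{a-b}\ .$$
So $f(0)$, $\H f_2(0)$ and $\RR(0)$ are all $o(I)$. By (\ref{hbounds}),
$$\big|\H\big(\re(\overline f\,\RR)\big)(0)\big|\lesssim A^{a+b}|\RR|_\ell\lesssim A^{a+2b}N\ .$$
The logarithmic derivative of $R\ell$ with respect to $t$ is $O(A^{a+2b})$. Hence, by (\ref{hbounds}) again,
$$|\H(\Phi(U)\partial_t\chi)(0)|\lesssim A^{2a+2b}N^{-1000}\ .$$
Both quantities are $o(I^2)$, because $a>3b$ and $A^b=N^{100}$.

Lemma \ref{virial} therefore gives
$$A'=\tfrac12I(1+o(1))\ ,\qquad J'=\tfrac14I^2(1+o(1))\ .$$
This proves (\ref{Aprime}). In particular $A$ is increasing. Moreover ${\bf j}=A^{-a}J=j(\gamma)+o(1)$ satisfies
$$\frac{d\,{\bf j}}{d\log A}=\tfrac12\big(br(\gamma)-aj(\gamma)\big)+o(1)\ .$$
By (\ref{ab}) and Proposition \ref{bubble}, on $[1-\kappa,1+\kappa]$ the function $br-aj$ has the sign of $\gamma-1$, and $j$ is strictly decreasing. So, given $\kappa'>0$, if $A$ is large and $|{\bf j}-j(1)|\ge\kappa'$, then ${\bf j}$ moves towards $j(1)$ with a speed bounded from below. Initially ${\bf j}=j(1)+o(1)$. Both assertions about $\gamma$ follow.
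\end{proof}

By (\ref{Aprime}), $A'\asymp A^{a-1}$ and $dS/dA\asymp A^{2b+1}$. Hence, for $t'\le t$,
\begin{equation}\label{time}
t-t'\lesssim A(t')^{2-a}\ ,\qquad S\asymp A^{2b+2}\ .
\end{equation}
All the inequalities in (T1) are therefore strict. We also note that $R\ell$ is decreasing.

\subsection{The trail}

\begin{Lemma}\label{trail}
For $R\ell\le|x|\le\pi$, the point $u(t,x)$ lies in the interior of $\TT$, and $|u(t,x)|\le A(t)+o(1)$, where $o(1)$ refers to $A_0\to\infty$.
\end{Lemma}

\begin{proof}
Cut $\chi_R\nabla h(V)$ smoothly into a part supported in $\{|\xi|\le R/2\}$ and a part supported in $\{R/4\le|\xi|\le2R\}$. By (\ref{hbounds}), both parts are bounded in $L^1$, and the second is $O(1/R)$ in $H^1$. So $\Pi_\R(\chi_R\nabla h(V))$ is $O(1/|\xi|)$ for $|\xi|\ge R$. By (\ref{redeq}),
$$|\partial_tU(t,x)|\lesssim A^{a+b}\frac\ell{|x|}+A^bN\ ,\qquad |x|\ge R\ell\ .$$

Fix $x$. Let $t_x\ge0$ be the first time at which $R\ell\le|x|$, and let $A_x,N_x$ be the values of $A,N$ at this time. Since $A$ increases,
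$$\int_{t_x}^tA^{a+b}\frac\ell{|x|}\,dt'\lesssim\frac{A_x^{-b}}{|x|}\int_{S(t_x)}^\infty e^{-S}\,dS\le A_x^{-b}N_x^{-2}\ .$$
By (\ref{Aprime}),
$$\int_{t_x}^tA^bN\,dt'\lesssim A_x^{b+2-a}N_x\lesssim A_x^{-b}N_x^{-2}\ .$$
The increment of $\mu$ obeys the same bound. By Lemma \ref{negative} and (\ref{time}),
$$|u_-(t,x)-u_-(t_x,x)|\lesssim(t-t_x)^{7/8}\lesssim A_x^{-2b}\ .$$
Since $u=U/q+u_--\mu$, we obtain
\begin{equation}\label{frozen}
|u(t,x)-u(t_x,x)|\lesssim A_x^{-b}N_x^{-2}\ .
\end{equation}

If $t_x>0$, then $|x|=R\ell$ at time $t_x$. From (\ref{core}), (\ref{uU}) and (\ref{frozen}), we get
$$\re u(t,x)=A_x+o(1)\ ,\qquad |\im u(t,x)|\lesssim A_x^{-b-3k/2}\ ,$$
which proves the claim.

If $t_x=0$, we combine (\ref{frozen}) with Lemma \ref{initial}. Either $|u(t,x)|<\Vert u_*\Vert_{L^\infty}+3$, or $2\le\re u(t,x)\le A_0+o(1)$ and $|\im u(t,x)|\lesssim A_0^{-b-3k/2}$. The claim follows in both cases.
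\end{proof}

\section{Proof of the blow-up theorem}\label{end}

For $|p|\le2$, let $u^p$ be the solution with datum (\ref{data}), and let $T(p)$ be its maximal time of existence. By Lemma \ref{initial}, conditions (T1)--(T3) hold strictly at $t=0$. By (\ref{improved}), (\ref{time}) and Lemmas \ref{amplitude} and \ref{trail}, they hold strictly on every trapped interval. So a solution can only cease to be trapped through (T4).

We claim that, for some $p$, the solution $u^p$ is trapped on every compact subinterval of $[0,T(p))$. Assume the contrary. Then, for every $p$, there is a first time $t_*(p)<T(p)$ at which $|A^{2b}w_u|\ge1$. By (\ref{outgoing}) and the continuity of the flow, $t_*$ is continuous. Hence
$$\Psi(p)=(A^{2b}w_u)(t_*(p))$$
is a continuous map from the ball $\{|p|\le2\}$ to $\E_u\setminus\{0\}$. If $|p|=2$, Lemma \ref{initial} gives $t_*(p)=0$ and $|\Psi(p)-p|\le\frac12$. This contradicts Brouwer's theorem, and proves the claim.

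Let $u=u^p$ be such a solution, and let $T=T(p)$. By (\ref{time}), $T\lesssim A_0^{2-a}$. Since $\Vert u\Vert_{L^\infty}\lesssim A$, the continuation criterion shows that the increasing function $A$ tends to infinity as $t\to T$. By Lemma \ref{amplitude}, $\gamma\to1$, and by (\ref{modul}), $\nu\to1$. As $br(1)=aj(1)$, we obtain
$$A'\sim aj(1)A^{a-1}\ ,\qquad S'\sim A^{a+2b}\ .$$
Therefore
$$A\sim\big(a(a-2)j(1)(T-t)\big)^{-1/(a-2)}\ ,\qquad S\sim\frac{A^{2b+2}}{(2b+2)\,aj(1)}\ .$$

By (\ref{core}), (\ref{uU}) and Lemma \ref{trail}, $\Vert u\Vert_{L^\infty}\sim A$. Now let $\frac12<s\le1$. Interpolating between $\Vert u\Vert_{H^{1/2}}\lesssim1$ and $\Vert u\Vert_{H^1}\lesssim\ell^{-1/2}$ gives $\Vert u\Vert_{H^s}\lesssim\ell^{1/2-s}$. Conversely, choose $\xi_1$ with $Q_1(\xi_1)\ne0$. Then $|u(t,\ell\xi_1)-u(t,0)|\gtrsim A^{-b}$, and the embedding $H^s\subset C^{s-1/2}$ gives $\Vert u\Vert_{H^s}\gtrsim A^{-b}\ell^{1/2-s}$. Hence
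$$\log\Vert u\Vert_{H^s}\sim(s-\tfrac12)S\ .$$

Returning to the original variables, we obtain (\ref{rates}) with
$$\alpha=\frac1{a-2}\ ,\qquad \beta=\frac{2b+2}{a-2}\ .$$
Finally, $T\to0$ and $u_0\to u_*$ in $H^{1/2}$ as $A_0\to\infty$. If $u_*=\Pi u_*$, then $u_0=\Pi u_0$, and the whole argument applies to (\ref{SZ}) with $u_-=0$ and $\mu=0$. This proves Theorem \ref{main}.\qed

\end{document}
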